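\documentclass[a4paper]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{fullpage}
\usepackage[T1]{fontenc}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{observation}{Observation}
\newtheorem{definition}{Definition}
\newtheorem{corollary}{Corollary}

\newcommand{\ex}{\operatorname{ex}}
\newcommand{\val}{\operatorname{val}}
\newcommand{\cF}{\mathcal F}
\newcommand{\cH}{\mathcal H}
\newcommand{\cL}{\mathcal L}
\newcommand{\cQ}{\mathcal Q}

\title{Circle Graphs and Outer-1-String Graphs\\ Can Be 3-Colored in Polynomial Time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
An outer-1-string graph records the crossings among curves that start on the boundary of a disk, stay in the disk, and pairwise cross at most once. Circle graphs, ray graphs and outersegment graphs are all of this kind. We show that \textsc{List 3-Coloring}, even with costs, can be solved in polynomial time on outer-1-string graphs given with a geometric representation. For circle graphs no representation has to be given. This settles the long-standing question of whether circle graphs can be 3-colored in polynomial time, or equivalently, whether a three-page book embedding with a prescribed vertex order can be found in polynomial time. The best previous bound was $n^{O(\log n)}$. The algorithm rests on a structural theorem: in every proper 3-coloring, every point of every curve can be joined to the boundary by a route that, together with the colors of all curves it meets, is described by $O(\log n)$ bits.
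\end{abstract}

\section{Introduction}
A family of curves in the plane defines a \emph{string graph}, which has one vertex per curve and one edge per intersecting pair. If the curves lie in a disk and each starts on its boundary, we obtain an \emph{outerstring graph}. If, in addition, no two curves cross more than once, we obtain an \emph{outer-1-string graph}. The last class contains the \emph{outersegment graphs}, whose curves are straight, and the \emph{ray graphs}, whose curves are half-lines clipped to a large disk~\cite{cardinal}. Its best-known members are the \emph{circle graphs}, which are defined by chords of a circle.

The boundary of the disk is a strong restriction. An, Oh and Xue~\cite{aox} proved that an $n$-vertex outerstring graph of arboricity $\alpha$ has treewidth $O(\alpha\log n)$. Hence many NP-hard problems, including \textsc{3-Coloring}, take polynomial time on sparse outerstring graphs. For dense graphs they branch on bicliques, which solves \textsc{List 3-Coloring} in $2^{O(\sqrt n\log^2 n)}$ time. Treewidth alone cannot handle the dense case, since $K_{t,t}$ is a 3-colorable circle graph.

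The dense case has been unresolved for decades, even for circle graphs. Computing their chromatic number is NP-hard~\cite{garey}, and so is deciding whether four colors suffice~\cite{unger88}. In 1992, Unger~\cite{unger92} announced a polynomial-time algorithm for three colors. The problem was nevertheless listed as open by Dujmovi\'c and Wood~\cite{dw} and by Eppstein~\cite{eppstein}, and Bachmann, Rutter and Stumpf~\cite{brs} showed that the announced algorithm is incorrect. The question is also central in graph drawing, because it is equivalent to deciding whether a graph with a prescribed vertex order has a book embedding with three pages. Recently, E~S, Ganian, Lokshtanov and Surianarayanan~\cite{egls} gave an $n^{O(\log n)}$-time algorithm, leaving polynomial time open.

\paragraph{Our results.}
We give a polynomial-time algorithm, and it works on all outer-1-string graphs. We state it for \textsc{Min-Cost 3-Coloring}. Here every vertex $v$ has a cost $c(v,i)\in\mathbb Q\cup\{\infty\}$ for each color $i\in\{1,2,3\}$. The task is to find a proper 3-coloring of minimum total cost, or to report that there is none of finite cost. With costs in $\{0,\infty\}$, this is \textsc{List 3-Coloring}.

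\begin{theorem}\label{thm:main}
\textsc{Min-Cost 3-Coloring} can be solved in deterministic polynomial time on outer-1-string graphs given with a geometric representation.
\end{theorem}

A chord diagram of a circle graph can be computed from the graph~\cite{gptc}. Therefore \textsc{3-Coloring} and \textsc{List 3-Coloring} on circle graphs, as well as three-page book embedding with a prescribed order, are in P (Section~\ref{sec:applications}). Unless $\mathrm P=\mathrm{NP}$, the theorem extends neither to four colors~\cite{unger88} nor to segments that need not start on the boundary~\cite{eet}. The degree of our polynomial is very large, and we have not tried to reduce it.

Our starting point is a step in the proof of~\cite{aox}: in a sparse representation, every point can be joined to the boundary by a curve meeting $O(\log n)$ strings. This fails in dense representations. We show that it becomes true again if we count bits instead of strings. A route may meet a linear number of strings, provided that the route and the colors of these strings come from a list of polynomial length (Theorem~\ref{thm:probes}). The route has to depend on the unknown coloring. We then show that such lists suffice for a dynamic program.

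Our proof uses the assumption that two curves cross at most once. It does not settle the problem for general outerstring graphs, nor for outer-1-string graphs given without a representation.

\paragraph{Related work.}
The algorithm of~\cite{egls} uses the fact that one side of a 3-colored biclique is monochromatic. It branches into polynomially many instances, each of which falls apart into balanced pieces, and recursing on the pieces causes the quasi-polynomial running time. Bieli\'nski, D\k{e}bski, Piecyk, Rz\k{a}\.zewski and \.Zuchowski~\cite{bdprz} extended quasi-polynomial-time solvability to a much larger hereditary class of ordered graphs. In contrast, \textsc{3-Coloring} is NP-hard on some classes that, like outerstring graphs, exclude a planar induced minor~\cite{bc,cmpr}.

We borrow several ideas. As in~\cite{egls}, the number of colors enters through one elementary fact, which for us is that two differently colored neighbors determine the color of a vertex. The geometric decay in Section~\ref{sec:step2} is modeled on the bound on the crossing-level in~\cite{aox}. Dynamic programming over regions with guessed boundaries was used for \textsc{Independent Set} on outerstring graphs by Keil, Mitchell, Pradhan and Vatshelle~\cite{keil}. Our regions are obtained by adapting the Sperner argument of Pilipczuk and Siebertz~\cite{ps} and of Dujmovi\'c et al.~\cite{djmmuw}. Finally, we use iterative compression~\cite{rsv}.

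\section{Preliminaries}\label{sec:prelim}
Let $D$ be a closed disk with boundary $C$, the \emph{ground}. A \emph{string} is a simple curve $w$ in $D$ that meets $C$ in exactly one point, which is an endpoint of $w$. This is the \emph{ground point} $g(w)$, and the other endpoint is the \emph{tip}. We orient $w$ from its ground point to its tip, so it has a left side and a right side.

A \emph{geometric representation} is a set $\Gamma$ of $n$ strings, any two of which share at most one point. As usual, we take the strings to be in general position: a shared point is a proper crossing interior to both strings, and it lies on no third string. The \emph{arrangement} of $\Gamma$ is the plane graph whose vertices are the ground points, tips and crossings, and whose edges are the parts of strings between consecutive vertices. It is a simple graph with $O(n^2)$ vertices. We assume that $\Gamma$ is given by its arrangement, embedded in $D$. A coloring of $\Gamma$ is \emph{proper} if crossing strings get different colors. Logarithms are to base two.

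If $w$ crosses $u$, we write $w[u]$ for the part of $w$ from $g(w)$ to the crossing. This part \emph{arrives} at $u$ either from the left or from the right.

\begin{observation}\label{obs:order}
Let $W$ be a set of pairwise disjoint strings that cross a string $u$. Going clockwise around $C$ from $g(u)$, we first meet the ground points of the strings of $W$ arriving from the left, in the order in which $u$ crosses them. We then meet those of the strings arriving from the right, in the opposite order.
\end{observation}
\begin{proof}
Cut $D$ open along $u$. The result is a disk whose boundary consists of $C$ and the two sides of $u$. The curves $w[u]$ with $w\in W$ are pairwise disjoint chords of this disk.
\end{proof}

\paragraph{Classes and probes.}
In Sections~\ref{sec:probes} and~\ref{sec:dp} we assume that $\Gamma$ comes with a partition into four \emph{classes}, each consisting of pairwise disjoint strings. The classes have nothing to do with the coloring we look for, and we remove the assumption in Section~\ref{sec:applications}.

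A \emph{probe} from a vertex $p$ of the arrangement consists of a walk in the arrangement from $p$ to a ground point, together with a color in $\{1,2,3\}$ for every string that contains a vertex of the walk. A 3-coloring of $\Gamma$ \emph{agrees} with the probe if it gives these strings the same colors.

\section{Polynomially Many Probes Suffice}\label{sec:probes}
This section proves our structural result.

\begin{theorem}\label{thm:probes}
Given $\Gamma$, its classes, and a vertex $p$ of the arrangement, we can compute in polynomial time a list of $n^{O(1)}$ probes from $p$ such that every proper 3-coloring of $\Gamma$ agrees with at least one of them.
\end{theorem}

The idea is to walk along a string toward the ground and to predict the color of each string we cross from nearby strings of its class. When a prediction fails, we have found two strings of one class with different colors. We then turn and follow one of them. This helps, because every string crossing both has a known color. The next definition describes the situation after such a turn.

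\begin{definition}
A \emph{pocket} is a triple $P=(x,u,u')$ of strings such that $u$ and $u'$ belong to the same class, both arrive at $x$ from the same side, and $x$ crosses $u$ before $u'$.
\begin{itemize}\setlength\itemsep{-0.1em}
\item Its \emph{stem} is $u[x]$. The \emph{top} of the stem is the crossing of $u$ and $x$.
\item Its \emph{lid} is the closed part of $x$ between the crossings with $u$ and $u'$.
\item Its \emph{base} is the open arc of $C$ between $g(u)$ and $g(u')$ that avoids $g(x)$.
\item Its \emph{region} $R(P)$ is the open region enclosed by the stem, the lid, $u'[x]$ and the base.
\end{itemize}
A string other than $x$ that crosses $u$ on the stem is \emph{forced} for $P$ if it also crosses the lid or $u'$. Otherwise it is \emph{loose} for $P$.
\end{definition}

From now on, we do not count $x$ among the strings crossing the stem.

\begin{observation}\label{obs:pocket}
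Let $P=(x,u,u')$ be a pocket. The string $x$ meets the closure of $R(P)$ only in the lid. A string that is loose for $P$ has its ground point in the base of $P$ or its tip in $R(P)$.
\end{observation}
\begin{proof}
After cutting $D$ open along $x$, the region $R(P)$ is the part between the chords $u[x]$ and $u'[x]$. This gives the first claim. A loose string crosses the curve formed by the stem, the lid and $u'[x]$ exactly once. So its two ends lie on different sides of this curve.
\end{proof}

Fix a pocket $P=(x,u,u')$. For a class and a side of $u$, list the strings of that class that cross the stem and arrive from that side, in order from the top of the stem to the ground. Such a list $w_1,\dots,w_k$ is a \emph{row} of $P$. Since no string of the class of $u$ crosses the stem, there are at most six nonempty rows. Each triple $(u,w_{i+1},w_i)$ is again a pocket. We call it a \emph{link} of $P$, and say that it \emph{joins} $w_i$ and $w_{i+1}$. A \emph{block} is a maximal sequence of consecutive links of one row in which the string shared by any two consecutive links is loose for $P$. For a set $\cH$ of pockets, the \emph{excess} of $P$ is
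\[
\ex(P,\cH)=\sum_{B\text{ a block of }P}\max\{0,\ |B\cap\cH|-1\}.
\]
One should think of $\cH$ as the pockets that are too expensive to turn into. We will be able to walk past one such link per block at no cost, and the excess counts the others.

The proof has three steps. We first bound the total excess of a well-spread family of pockets. We then use this bound to give every pocket a \emph{rank} of at most $\log n+1$, so that apart from one link per block, few of its links have high rank. Finally, we show that a pocket of rank $r$ needs only $2^{O(r)}$ probes. The first two steps do not involve colors.

\subsection{Step 1. Upper Bound on the Total Excess}\label{sec:step1}
A family $\cF$ of pockets is \emph{scattered} if
\begin{itemize}\setlength\itemsep{-0.1em}
\item their stems lie on distinct strings of a single class,
\item their bases are pairwise disjoint, and
\item every tip of a string of $\Gamma$ lies in at most two of their regions.
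\end{itemize}
By Observation~\ref{obs:pocket}, \emph{a string is loose for at most three pockets of a scattered family}. Let $\nu(\cH)$ be the maximum size of a scattered subfamily of $\cH$. Our goal in this step is the following inequality.

\begin{lemma}\label{lem:excess}
For every scattered family $\cF$ and every set $\cH$ of pockets,
\[
\sum_{P\in\cF}\ex(P,\cH)\le 144\,|\cF|+18\,\nu(\cH).
\]
\end{lemma}

Fix a scattered family $\cF$ of size $m\ge1$, and a class $W$ other than the one containing its stems. Shorten each of these $m$ stems slightly at its top, so that it leaves its lid but keeps all its other crossings. We call the resulting curves \emph{posts}. The posts are pairwise disjoint, each starts on $C$, and each crosses a string of $W$ at most once. The \emph{itinerary} of $w\in W$ is the sequence of posts that $w$ crosses, in order. We first show that the itineraries are well behaved on $O(m)$ arcs of the ground.

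\begin{lemma}\label{lem:itinerary}
There is a set $Z_0\subset C$ of at most $16m$ points, containing the ground points of all posts and no ground point of $W$, with the following property. If $w,w'\in W$ have their ground points in the same arc of $C\setminus Z_0$, then one of their itineraries is a prefix of the other, and they arrive from the same side at every post that both cross.
\end{lemma}
\begin{proof}
We mark three kinds of points, always avoiding the ground points of $W$.

\emph{Sides.} For each post, mark its ground point. By Observation~\ref{obs:order}, one further mark separates the ground points of the strings arriving at it from the left from those arriving from the right. This uses at most $2m$ marks.

\emph{First posts.} Starting at a marked point, list the strings of $W$ with nonempty itinerary in their order along $C$. Label each by the first post it crosses. The labels contain no subsequence $\sigma,\tau,\sigma,\tau$ with $\sigma\ne\tau$. Otherwise, the two posts and the initial parts of the four strings would form two disjoint connected sets joining interleaved pairs of points of $C$. A sequence over $m$ symbols without such a subsequence changes its symbol at most $2m-2$ times~\cite{ds}. At each change, mark a point between the two ground points.

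\emph{Next posts.} Fix a post $\sigma$ and one of its sides. List the strings of $W$ that arrive at $\sigma$ from this side and later cross another post, in their order along $\sigma$ from the ground. Label each by the post following $\sigma$ in its itinerary, and call its part between these two posts its \emph{piece}.

We claim that equal labels are consecutive. Let $w_1,w_2,w_3$ appear in this order, where $w_1$ and $w_3$ have label $\tau$. Their two pieces, with the parts of $\sigma$ and $\tau$ between them, form a simple closed curve $J$ in the interior of $D$. The part of $\sigma$ before its crossing with $w_1$ avoids $J$ and reaches $C$, so it lies outside $J$. As all three pieces leave $\sigma$ on the same side, the piece of $w_2$ therefore starts inside $J$. It cannot cross $w_1$ or $w_3$, and it cannot cross $\sigma$ again. Every post other than $\sigma$ and $\tau$ avoids $J$ and reaches $C$, so it lies outside $J$. Hence $w_2$ has label $\tau$, which proves the claim.

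At each change of label, mark a point between the two ground points, on the arc that avoids the ground point of $\sigma$. To count these marks, join two posts by an edge if they are consecutive in some itinerary. This simple graph is planar, as we see by contracting each post to a point. By the claim, each side of $\sigma$ needs at most $\deg(\sigma)$ marks. The degrees sum to at most $6m$, so we use at most $12m$ marks.

Let $Z_0$ be the set of all marks, and let $g(w)$ and $g(w')$ lie in one arc of $C\setminus Z_0$. The marks of the first kind give the statement about sides. By the marks of the second kind, the two itineraries start with the same post unless one is empty. Suppose that both contain a post $\sigma$ and both continue after it. By Observation~\ref{obs:order}, every string listed between $w$ and $w'$ at $\sigma$ has its ground point in the same arc. So the label does not change between them, and the next posts coincide. The lemma follows by induction along the itineraries.
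\end{proof}

Pockets with disjoint bases can have heavily overlapping regions, since one pocket can enter another through its lid. The next lemma rules this out for links whose bases avoid $Z_0$. By a \emph{$W$-link} we mean a link of a pocket of $\cF$ that joins two strings of $W$. It is a \emph{left} or a \emph{right} $W$-link according to the side from which these strings arrive at its lid.

\begin{lemma}\label{lem:scattered}
Let $\cL$ be a family of left $W$-links, or a family of right $W$-links, whose bases are pairwise disjoint and avoid $Z_0$. Then $\cL$ is scattered.
\end{lemma}
\begin{proof}
By Observation~\ref{obs:order}, the base of a left link extends clockwise from the ground point of its stem, and the base of a right link extends counterclockwise. Since the bases are disjoint, the stems of $\cL$ lie on distinct strings of $W$.

It remains to show that a tip $z$ lies in at most two regions. The \emph{trunk} of $w\in W$ is its part from $g(w)$ to its last crossing with a post, and is empty if there is no such crossing. The trunks are pairwise disjoint slits in $D$, so they do not disconnect the interior of $D$. The point $z$ lies on no trunk and on no post. Hence some curve in the interior of $D$ leads from $z$ to a post and avoids all trunks. Let $q$ be its first point on a post, and let $\sigma$ be that post.

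Suppose that $z\in R(L)$ for a link $L=(u,w,w')$ of $\cL$. We claim that $w$ and $w'$ both cross $\sigma$, that they arrive from the same side, and that $q$ lies strictly between the two crossings. The boundary of $R(L)$ consists of parts of two trunks, a part of a post, and an arc of $C$. So $q$ lies in the closure of $R(L)$. If $\sigma$ is the post on $u$, then $q$ lies on the lid of $L$ by Observation~\ref{obs:pocket}, and the claim holds.

Otherwise $\sigma$ is disjoint from the lid. Its ground point belongs to $Z_0$, so it lies outside the closure of $R(L)$. Thus $\sigma$ crosses $w[u]$ or $w'[u]$. The points $g(w)$ and $g(w')$ lie in one arc of $C\setminus Z_0$, so by Lemma~\ref{lem:itinerary} the two itineraries agree up to the post on $u$. Hence $\sigma$ crosses both $w[u]$ and $w'[u]$, once each, and they arrive from the same side. The part of $\sigma$ in the closure of $R(L)$ is exactly the part between these crossings. This proves the claim.

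Now take two links of $\cL$ whose strings arrive at $\sigma$ from the same side. Their bases are disjoint and avoid the ground point of $\sigma$. By Observation~\ref{obs:order}, they cut out parts of $\sigma$ with disjoint interiors. So for each side of $\sigma$, at most one link of $\cL$ has $z$ in its region.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:excess}]
Consider the left $W$-links in $\cH$ whose bases avoid $Z_0$. By Lemma~\ref{lem:scattered}, at most $\nu(\cH)$ of them have pairwise disjoint bases. These bases are open intervals of $C\setminus Z_0$, so $\nu(\cH)$ points pierce all of them. The same holds for right $W$-links. We thus obtain a set $Z\supseteq Z_0$ with
\[
|Z|\le16m+2\nu(\cH)
\]
that meets the base of every $W$-link in $\cH$ and contains no ground point of $W$.

Let $P\in\cF$, and consider a block of $P$ formed by $W$-links. Its contribution to $\ex(P,\cH)$ is the number of pairs $L,L'$ of links that are consecutive among its links in $\cH$. For such a pair, let $S$ be the set of strings of the row lying between $L$ and $L'$. That is, if $L$ joins $w_i,w_{i+1}$ and $L'$ joins $w_j,w_{j+1}$ with $i<j$, then $S=\{w_{i+1},\dots,w_j\}$. This set is nonempty, and all its strings are loose for $P$. Charge the pair to an arc $K$ of $C\setminus Z$ that contains the ground point of a string of $S$.

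Every string of $W$ that has its ground point in $K$ and crosses the stem of $P$ belongs to $S$. Indeed, it lies in the same row as $S$ by Lemma~\ref{lem:itinerary}. By Observation~\ref{obs:order}, the bases of $L$ and $L'$ separate the ground points of $S$ from those of the rest of the row, and both bases meet $Z$. Different pairs for $P$ have disjoint sets $S$, so $P$ charges $K$ at most once.

Let $w_K$ be a string with the longest itinerary among the strings of $W$ with ground point in $K$. By Lemma~\ref{lem:itinerary}, it crosses the stem of every pocket that charges $K$. By the previous paragraph, it is loose for each of them. Therefore at most three pockets charge $K$.

There are $|Z|$ arcs, so the blocks of $W$-links contribute at most $3|Z|\le48m+6\nu(\cH)$ in total. Summing over the three choices of $W$ proves the lemma.
\end{proof}

\subsection{Step 2. Upper Bound on the Rank of a Pocket}\label{sec:step2}
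Let $\cH_0$ be the set of all pockets. For $r\ge1$, let
\[
\cH_r=\bigl\{P\in\cH_{r-1} : \ex(P,\cH_s)>66\cdot4^{r-s}\text{ for some }s\text{ with }0\le s<r\bigr\}.
\]
The \emph{rank} of a pocket $P$ is the least $r$ with $P\notin\cH_r$. Thus $\cH_s$ is the set of pockets of rank greater than $s$.

\begin{lemma}\label{lem:decay}
For every $r\ge0$, we have $\nu(\cH_r)\le n/2^r$. In particular, every pocket has rank at most $\log n+1$.
\end{lemma}
\begin{proof}
We use induction on $r$. The case $r=0$ holds because the stems of a scattered family lie on distinct strings. Let $r\ge1$, and let $\cF\subseteq\cH_r$ be scattered of size $m$. For each $s<r$, Lemma~\ref{lem:excess} bounds the number of pockets $P\in\cF$ with $\ex(P,\cH_s)>66\cdot4^{r-s}$. Every pocket of $\cF$ is counted for some $s$, so
\[
m\le\sum_{s=0}^{r-1}\frac{144m+18n/2^s}{66\cdot4^{r-s}}
\le\frac{144m}{66}\sum_{i\ge1}4^{-i}+\frac{18n}{66\cdot2^r}\sum_{i\ge1}2^{-i}
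=\frac{48}{66}\,m+\frac{18}{66}\cdot\frac n{2^r}.
\]
Hence $m\le n/2^r$. A single pocket forms a scattered family, so $\cH_r$ is empty when $r>\log n$.
\end{proof}

There are at most $n^3$ pockets, and the definition of $\cH_r$ does not involve $\nu$. So all ranks can be computed in polynomial time.

We now sort the links of a pocket $P$ of rank $r$ into three kinds. In each block, fix one link of maximum rank and call it \emph{reserved}. An unreserved link is \emph{costly} if its rank is at least $r$, and it is an \emph{exit} otherwise.

\begin{lemma}\label{lem:links}
A pocket $P$ of rank $r$ has at most $264$ costly links. For $1\le s<r$, it has at most $264\cdot4^{r-s}$ exits of rank $s$.
\end{lemma}
\begin{proof}
If a block meets $\cH_t$, then its reserved link lies in $\cH_t$. So the number of unreserved links of $P$ in $\cH_t$ equals $\ex(P,\cH_t)$. Since $P\in\cH_{r-1}\setminus\cH_r$, this number is at most $66\cdot4^{r-t}$ for every $t<r$. Take $t=r-1$ and $t=s-1$.
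\end{proof}

\subsection{Step 3. Enumeration of the Probes}\label{sec:step3}
Let $M=2113\cdot3^{542}$.

\begin{lemma}\label{lem:enumerate}
Let $P=(x,u,u')$ be a pocket of rank $r$. Let $f$ assign colors to the strings meeting its lid, with $f(u)\ne f(u')$. In $M^rn^{O(1)}$ time, we can list at most $M^r$ probes from the top of the stem such that every proper 3-coloring extending $f$ agrees with one of them.
\end{lemma}
\begin{proof}
We use induction on $r$. Let $\varphi$ be a proper 3-coloring extending $f$. The color of every forced string follows from $f$. Either the string meets the lid, or it crosses both $u$ and $u'$ and so has the third color.

Walk down the stem from its top. Stop as soon as we have met both strings of an exit whose two strings have different colors in $\varphi$, and call this exit the \emph{stopping link}. If this never happens, stop at the ground. A string of a row is \emph{seen} if it crosses the part of the stem we have traversed, including the last point. The seen strings form a prefix of each row. Every exit that joins two seen strings, other than the stopping link, joins strings of equal color.

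We claim that the place where we stop, together with the colors of at most $542$ strings specified by that place, determines the colors of all seen strings. Call a seen string an \emph{anchor} if
\begin{itemize}\setlength\itemsep{-0.1em}
\item it is forced,
\item it is the first or the last seen string of its row, or
\item it is one of the two strings joined by a costly link or by the stopping link.
\end{itemize}
By Lemma~\ref{lem:links}, at most $2\cdot6+2\cdot264+2=542$ anchors are not forced.

Let $w_i$ be a seen string that is not an anchor. Let $w_a$ and $w_b$ be the nearest anchors in its row with $a<i<b$. All strings strictly between them are loose, so the links from $w_a$ to $w_b$ lie in one block. Each of these links involves a string that is not an anchor, so it is neither costly nor the stopping link. At most one of them is reserved, and the others are exits joining strings of equal color. Thus $\varphi(w_i)=\varphi(w_a)$ if no reserved link lies between $w_a$ and $w_i$, and $\varphi(w_i)=\varphi(w_b)$ otherwise. This proves the claim.

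The algorithm tries every stopping place, that is, every exit and the ground. For each, it tries all colorings of the anchors that are not forced, and computes the colors of the seen strings as above. If the stopping place is the ground, it has a probe. If it is an exit $L$, the algorithm discards the choice unless the two strings of $L$ have different colors. The lid of $L$ lies in the traversed part of the stem, so every string meeting it has been colored. Moreover, we stand at the top of the stem of $L$, and $L$ has rank less than $r$. The algorithm therefore recurses on $L$ and appends each returned probe to the walk so far, discarding those that give some string two colors.

By induction, $\varphi$ agrees with one of the resulting probes. By Lemma~\ref{lem:links}, the number of branches, including the discarded ones, is at most
\[
3^{542}\Bigl(1+\sum_{s=1}^{r-1}264\cdot4^{r-s}M^s\Bigr)
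\le3^{542}\bigl(1+2112\,M^{r-1}\bigr)\le M^r.
\]
Here we used $\sum_{i\ge1}(4/M)^i\le8/M$. Each branch takes polynomial time.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:probes}]
Let $u$ be a string containing $p$. Arrange the strings that cross $u$ between $p$ and $g(u)$, including at $p$, into at most six rows by class and side, and define links as before. For a proper 3-coloring $\varphi$, walk along $u$ from $p$ toward $g(u)$. Stop as soon as we have met both strings of a link with two different colors, or else at the ground.

Except for the string at which we stop, the seen strings of each row have a common color. So there are at most $n$ stopping places, and each admits at most $3^8$ colorings of $u$ and the seen strings. We try all of them. Whenever we stop at a link, we continue with Lemma~\ref{lem:enumerate}. By Lemma~\ref{lem:decay}, this gives at most $3^8\,n\,M^{\log n+1}=n^{O(1)}$ probes in polynomial time.
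\end{proof}

\section{Dynamic Programming over the Probes}\label{sec:dp}
We now turn Theorem~\ref{thm:probes} into an algorithm. Guessing a separator and recursing would take quasi-polynomial time. Instead, we show that it is enough to consider regions bounded by parts of at most nine probes, of which there are polynomially many.

\paragraph{Labelings of a triangulation.}
Add to the arrangement a vertex $o$ outside $D$, adjacent to all ground points. Add further edges to obtain a simple plane triangulation $H$, drawn with $o$ on its outer face. The edges of the arrangement are called \emph{string edges}.

A \emph{label} of a vertex of $H$ gives distinct colors to the at most two strings containing it. The vertex $o$ has only the empty label. A labeling of a subgraph is \emph{consistent} if the two ends of each of its string edges give the same color to the string of that edge. The label giving color $i$ to $w$ at $g(w)$ costs $c(w,i)$, and all labels at other vertices cost zero. Consistent labelings of $H$ then correspond to proper 3-colorings of $\Gamma$ with the same cost.

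Apply Theorem~\ref{thm:probes} to every vertex of the arrangement, and discard the probes that give two crossing strings the same color. Extend each remaining walk to $o$, shorten it to a path, and label its vertices by the colors of the probe. Let $\cQ$ be the set of all labeled subpaths of these paths, including single vertices. Then $|\cQ|=n^{O(1)}$. For every consistent labeling $\lambda$ of $H$, every vertex has a path to $o$ in $\cQ$ that agrees with $\lambda$.

\paragraph{Frames.}
A \emph{frame} is a labeled cycle of $H$ whose vertices can be partitioned into at most nine subpaths of the cycle, each belonging to $\cQ$. All frames can be listed in polynomial time. A \emph{split} of a frame $F$ is a set of two, three or four frames such that
\begin{itemize}\setlength\itemsep{-0.1em}
\item the sets of faces that they enclose partition the set of faces enclosed by $F$, and
\item they agree with one another and with $F$ on the labels of common vertices.
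\end{itemize}

We use Sperner's lemma in the following form; see~\cite{djmmuw}. Consider a plane graph whose inner faces are triangles and whose outer boundary is a cycle, partitioned into three nonempty paths $A_1,A_2,A_3$. Give every vertex an index in $\{1,2,3\}$, so that the vertices of $A_i$ get index $i$. Then some inner face has all three indices.

In~\cite{ps,djmmuw} the lemma is applied to paths of one spanning tree. Our paths may cross one another, which leads to the second case below.

\begin{lemma}\label{lem:split}
Let $\lambda$ be a consistent labeling of $H$. Every frame $F$ that agrees with $\lambda$ and encloses at least two faces has a split into frames that agree with $\lambda$.
\end{lemma}
\begin{proof}
Call a path \emph{good} if it belongs to $\cQ$ when labeled by $\lambda$. Single vertices are good, and so are subpaths of good paths. Partition $F$ into three nonempty paths $A_1,A_2,A_3$, each a union of at most three good paths.

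Every vertex $v$ on or inside $F$ has a good path to $o$, and $o$ is not strictly inside $F$. Cut this path at its first vertex on $F$, and give $v$ the index $i$ if that vertex lies in $A_i$. Sperner's lemma yields a face $v_1v_2v_3$ enclosed by $F$ and good paths $Q_1,Q_2,Q_3$ such that $Q_i$ leads from $v_i$ to a vertex $q_i\in A_i$. All other vertices of $Q_i$ lie strictly inside $F$. For $i\ne j$, let $F_{ij}$ be the path of $F$ from $q_i$ to $q_j$ that avoids the third of these vertices. It lies in $A_i\cup A_j$, so it consists of at most six good paths.

Suppose first that $Q_1,Q_2,Q_3$ are pairwise disjoint. For each pair $i\ne j$, the paths $F_{ij},Q_i,Q_j$ and the edge $v_iv_j$ form a cycle, unless $F_{ij}$ is the edge $v_iv_j$ itself. Each such cycle consists of at most eight good paths. These cycles and the triangle $v_1v_2v_3$ partition the faces enclosed by $F$. Since $F$ encloses at least two faces, they form a split.

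Now suppose that two of the paths meet, say $Q_1$ and $Q_2$. A vertex common to two of the paths lies strictly inside $F$, since the $q_i$ are distinct. In particular, $Q_1$ starts strictly inside $F$. Let $Q_2'$ be the part of $Q_2$ from its last vertex on $Q_1$ to $q_2$. Consider the walk that starts at $v_1$, steps to $v_3$ and follows $Q_3$. Let $Q_3'$ be its part from its last vertex on $Q_1\cup Q_2'$ to $q_3$.

Then $T=Q_1\cup Q_2'\cup Q_3'$ is a tree. It meets $F$ exactly in $q_1,q_2,q_3$, and these are leaves of $T$. Its vertex set is partitioned into three good paths, namely $Q_1$ and the paths $Q_2'$ and $Q_3'$ without their first vertices. So every path in $T$ consists of at most three good paths. The minimal subtree containing $q_1,q_2,q_3$ is a subdivided claw, which cuts the inside of $F$ into three regions. Each region is bounded by some $F_{ij}$ and the path of $T$ from $q_i$ to $q_j$. These three cycles consist of at most nine good paths each, so they form a split.
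\end{proof}

\begin{lemma}\label{lem:dp}
Given $\Gamma$ and its partition into four classes, \textsc{Min-Cost 3-Coloring} can be solved in polynomial time.
\end{lemma}
\begin{proof}
We compute a value $\val(F)$ for each frame $F$, in increasing order of the number of enclosed faces. If $F$ encloses one face, then $\val(F)$ is $0$ if its labeling is consistent and $\infty$ otherwise. For any other frame, $\val(F)$ is the minimum, over all splits $\{F_1,\dots,F_k\}$ of $F$, of
\[
\sum_{i=1}^k\val(F_i)+\bigl(\text{the cost of the labels on }(V(F_1)\cup\dots\cup V(F_k))\setminus V(F)\bigr).
\]
The value is $\infty$ if $F$ has no split. Since $k\le4$, the computation takes polynomial time.

If $\val(F)$ is finite, then the labeling of $F$ extends consistently to everything on and inside $F$, with cost $\val(F)$ on the vertices strictly inside. This follows by induction. A vertex strictly inside some $F_i$ has all its faces enclosed by $F_i$, so it lies neither on $F$ nor on or inside another $F_j$. Hence the extensions for $F_1,\dots,F_k$ fit together, and no cost is counted twice. Every edge on or inside $F$ lies on a face enclosed by some $F_i$, so the combined labeling is consistent.

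Conversely, let $\lambda$ be a consistent labeling of $H$, and let $F$ be a frame that agrees with it. By Lemma~\ref{lem:split} and induction, $\val(F)$ is at most the cost of $\lambda$ strictly inside $F$. The outer triangle of $H$, labeled by $\lambda$, is such a frame.

Therefore the optimum is the minimum, over the frames $F$ on the outer triangle, of $\val(F)$ plus the cost of the labels of $F$. If it is finite, tracing back the splits gives an optimal coloring.
\end{proof}

\section{Algorithmic Applications}\label{sec:applications}
It remains to find the four classes. We do so by iterative compression.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $\Gamma=\{w_1,\dots,w_n\}$ and $\Gamma_i=\{w_1,\dots,w_i\}$. A proper 3-coloring of $\Gamma_{i-1}$, together with the singleton $\{w_i\}$, partitions $\Gamma_i$ into four classes of pairwise disjoint strings. So Lemma~\ref{lem:dp} with zero costs either finds a proper 3-coloring of $\Gamma_i$ or shows that there is none. In the latter case, $\Gamma$ has none either. After $n$ successful rounds we have a proper 3-coloring of $\Gamma$. We use its color classes and one empty class in a last application of Lemma~\ref{lem:dp}, now with the given costs.
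\end{proof}

\begin{corollary}\label{cor:circle}
\textsc{3-Coloring}, \textsc{List 3-Coloring} and \textsc{Min-Cost 3-Coloring} can be solved in polynomial time on circle graphs, without a given representation.
\end{corollary}
\begin{proof}
A chord diagram with distinct endpoints can be computed in polynomial time~\cite{gptc}. Draw it so that no three chords meet in a point. From each chord, remove a short piece at one end that contains no crossing. This gives a geometric representation of the same graph, and Theorem~\ref{thm:main} applies.
\end{proof}

\paragraph{Book embeddings.}
Let $G$ be any graph with a linear order $\prec$ on its vertices. Two edges $ab$ and $cd$ \emph{conflict} if $a\prec c\prec b\prec d$. A \emph{$k$-page book embedding} of $(G,\prec)$ assigns the edges to $k$ pages so that conflicting edges get different pages. The graph of conflicts is a circle graph, and every circle graph arises in this way; see~\cite{brs}. The problem is thus easy for $k\le2$ and NP-complete for $k\ge4$~\cite{unger88}. Corollary~\ref{cor:circle} closes the remaining case.

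\begin{corollary}
In polynomial time, we can find a three-page book embedding of a given ordered graph or report that none exists. This remains true if every edge comes with a list of permitted pages.
\end{corollary}

\paragraph{Independent odd cycle transversals.}
An \emph{independent odd cycle transversal} is an independent set whose removal leaves a bipartite graph. These sets are exactly the first color classes of proper 3-colorings. Letting color $1$ cost the weight of a vertex and the other colors cost zero, we obtain the following.

\begin{corollary}
A minimum-weight independent odd cycle transversal, if one exists, can be found in polynomial time in circle graphs, and in outer-1-string graphs given with a geometric representation.
\end{corollary}

\end{document}
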